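\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{\textbf{A continuum of area-minimizing surfaces spanning one curve in the Lobachevsky space}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a Jordan curve at infinity of the Lobachevsky space which is spanned by continuum many absolutely area-minimizing surfaces. The number of solutions that can be told apart in a ball of radius $R$ is doubly exponential in $R$. The same method shows that a normal cover of a closed Riemannian manifold contains area-minimizing hypersurfaces of positive density if and only if its deck group is nonamenable.
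\end{abstract}

\section{Introduction}

Area-minimizing surfaces are often compared to the interfaces of a ferromagnet at zero temperature. The boundary curve plays the part of the boundary condition, and the surfaces spanning it are the ground states. In the Lobachevsky space $\HH$ the curve can be placed on the sphere at infinity. This is the asymptotic Plateau problem, for which Anderson proved the existence of solutions \cite{A1,A2}. Their number is less well understood. The solution is unique for star-shaped curves, by Hardt and Lin \cite{HL}. Coskunuzer proved uniqueness for a dense set of curves, and also exhibited curves with more than one solution \cite{C}.

Large families of surfaces have been found under weaker notions of minimality. Anderson constructed a curve spanned by infinitely many complete minimal surfaces \cite{A2}. Huang and Wang found quasi-Fuchsian manifolds with arbitrarily many closed minimal surfaces \cite{HW1}. Later Huang, Lowe and Seppi constructed a quasicircle spanned by uncountably many \emph{stable} minimal discs \cite{HLS}. In the language of the ferromagnet these are critical points or metastable states. To our knowledge it has remained open whether one Jordan curve can have infinitely many true ground states, that is, absolutely area-minimizing surfaces.

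For the Ising model on the Lobachevsky plane a very large family of ground states is known. Series and Sinai constructed states with one interface \cite{SS}. Gandolfo, Ruiz and Shlosman \cite{GRS} then discovered the \emph{millefeuilles}, in which the two phases alternate throughout the plane; see \cite{DCL,V} for later work. Their key observation is that, when the boundary of a region is comparable to its volume, interfaces can have positive density while no bounded surgery is able to shorten them.

The purpose of this paper is to answer the question above by means of that observation. We construct a quasi-Fuchsian limit curve spanned by continuum many connected area-minimizing surfaces. These surfaces split a set of at most $Ce^{2R}$ points in the ball of radius $R$ in at least $\exp(e^{cR})$ different ways (Theorem \ref{main}). We do not control their topology, so our result does not contain the statement of \cite{HLS} about discs.

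The guiding picture is as follows. The convex hull of our curve is a thickened Lobachevsky plane, threaded by short, strongly twisted axes of symmetry. An area-minimizing surface has to break the symmetry near each of them, and its choice acts as an Ising spin. We look for millefeuille arrangements of these spins. The explicit geodesics of \cite{GRS} are not available here. Instead we start from independent random choices and apply area-decreasing surgeries everywhere. Nonamenability prevents this process from ending in a single phase.

Three further ideas are borrowed. The use of short twisted geodesics as obstacles to minimal surfaces goes back to Hass and Thurston; see \cite{HW2}. The principle that an optimal invariant random configuration admits no local improvement appears in Bowen's work on packings \cite{B}. The entropy inequality of Section \ref{entropy} is a form of one due to Cs\'oka, Harangi and Vir\'ag \cite{CHV}, and we include its proof.

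In the next section we construct the curve and the random sets. In Section 3 we show that these sets converge to minimizers and retain their entropy, which gives the main theorem. Section 4 treats minimizing hypersurfaces of positive density in covering spaces.

\section{Minimizing sets and their symmetries}

Let $X$ be a complete connected Riemannian manifold of dimension $n\geq2$. Measurable subsets of $X$ are taken modulo null sets, with the topology of $L^1_{\rm loc}$ convergence. We write $|E|$ for the volume of $E$, $|DE|$ for its perimeter measure, and $P(E;U)=|DE|(U)$. For open $U$ the function $P(\cdot\,;U)$ is lower semicontinuous.

\begin{definition}
A set $E$ of locally finite perimeter is \textbf{$\varepsilon$-minimizing} if
\[
P(E;U)\leq P(F;U)+\varepsilon|E\sd F|
\]
whenever $U$ is bounded and open and $E\sd F\Subset U$. For $\varepsilon=0$ we call it \textbf{minimizing}.
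\end{definition}

We use the following standard facts; see \cite[Part III]{M} and \cite[Chapter 7]{S}. Their proofs are local and apply to Riemannian metrics.

\begin{itemize}
\item[(M1)] The $1$-minimizing sets form a compact space. A limit of $\varepsilon_k$-minimizing sets with $\varepsilon_k\to\varepsilon$ is $\varepsilon$-minimizing.
\item[(M2)] A minimizing set has an open representative, which we always use, such that $\partial E=\supp|DE|$. This boundary is a smooth properly embedded minimal hypersurface if $n\leq7$. In general it is smooth outside a closed set of dimension at most $n-8$.
\item[(M3)] If minimizing sets $E_k$ converge to $E$, then $\partial E_k\to\partial E$ locally in the Hausdorff sense. If $X$ has a cocompact isometry group, there is $c_0>0$ such that $P(E;B(x,1))\geq c_0$ for all minimizing $E$ and all $x\in\partial E$.
\end{itemize}

In $\HH$ every compact $2$-cycle modulo $2$ bounds a set. Hence $E$ is minimizing exactly when each compact piece of $\partial E$ has least area among all surfaces with the same boundary, of any topology. This is what we mean by an absolutely area-minimizing surface.

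We need symmetries that may exchange the two phases. Let a finitely generated group $\Gamma$ act properly on $X$ by isometries, possibly with a finite kernel, and let $\sgn:\Gamma\to\{\pm1\}$ be a homomorphism. Put
\[
\gamma*E=\gamma E\ \text{ if }\sgn\gamma=1,\qquad
\gamma*E=X\setminus\gamma E\ \text{ if }\sgn\gamma=-1.
\]
A set is \emph{symmetric} if $\gamma*E=E$ for all $\gamma$.

\begin{definition}\label{bc}
A \textbf{boundary condition} is a pair of disjoint open sets $O_+,O_-$ of locally finite perimeter, possibly empty, with the three properties below. A set $E$ is called \textbf{admissible} if $O_+\subset E\subset X\setminus O_-$.
\begin{enumerate}
\item An element $\gamma$ preserves both sets if $\sgn\gamma=1$, and exchanges them otherwise.
\item The action of $\Gamma$ on $K=X\setminus(O_+\cup O_-)$ is cocompact.
\item If $E$ is admissible, $U$ is bounded and open, and $F\sd E\Subset U$, then $F'=(F\cup O_+)\setminus O_-$ satisfies $P(F';U)\leq P(F;U)$.
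\end{enumerate}
\end{definition}

In property 3 we also have $F'\sd E\subset F\sd E$. So to check that an admissible set is $\varepsilon$-minimizing, it suffices to use admissible competitors. Let $\M_\varepsilon$ be the space of admissible $\varepsilon$-minimizing sets, and let $\M=\M_0$. By (M1), for $\varepsilon\leq1$ these are compact $\Gamma$-spaces, and $\M=\bigcap_{\varepsilon>0}\M_\varepsilon$.

\bigskip

\textbf{Construction 1: the curve.} We use the upper half-space model of $\HH$, with boundary $\hat{\mathbb{C}}$. Fix $s>0$, and put
\[
\lambda=e^s,\qquad f(z)=z|z|^{i\pi/(2s)}.
\]
The map $f$ is quasiconformal, fixes $0,1,\infty$, and sends the real line to a double logarithmic spiral. It is multiplicative, and $f(\pm\lambda^j)=\pm i^j\lambda^j$.

The M\"obius map $a_j(z)=\lambda^{2j}/z$ is the half-turn about the geodesic joining $\pm\lambda^j$. All the $a_j$, $j\in\mathbb{Z}$, lie in the group $D$ generated by $a_0$ and $a_1$. By multiplicativity each $fa_jf^{-1}$ is a M\"obius map. Hence the Beltrami coefficient $\nu_f$ of $f$ is $D$-invariant.

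We now enlarge $D$. There are arbitrarily small $\rho>0$ for which
\[
m=\frac{\sqrt{\lambda^2+\rho^2}-\sqrt{1+\rho^2}}{\sqrt2\,\rho}
\]
is an integer; fix one. Consider the circles of radius $\rho$ centered at the points $\pm(\sqrt{1+\rho^2}+k\sqrt2\,\rho)$, $k=0,\dots,m$. They form two chains. In each chain consecutive circles are orthogonal, the first is orthogonal to $|z|=1$, and the last is orthogonal to $|z|=\lambda$. For small $\rho$ there are no other intersections. Removing the small discs from the half-annulus $\{1\leq|z|\leq\lambda,\ \operatorname{Im}z>0\}$ therefore leaves a compact right-angled polygon $\Pi$ in the Lobachevsky plane.

To each side of $\Pi$, lying on a circle $|z-x|=r$, attach the half-turn $z\mapsto x+r^2/(z-x)$. It is the reflection in that circle followed by complex conjugation, so it exchanges the two half-planes. Let $\Gamma_0\supset D$ be the group generated by these half-turns. By Poincar\'e's polygon theorem, $\Gamma_0$ is isomorphic to the reflection group of $\Pi$. It has the fundamental domain $\Pi\cup\Pi^*$ in $\mathbb{C}\setminus\mathbb{R}$, where $\Pi^*$ is the complex conjugate of $\Pi$. It contains a closed Fuchsian surface group of finite index, so it is nonamenable.

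Let $\nu$ be the $\Gamma_0$-invariant Beltrami coefficient equal to $\nu_f$ on $\Pi\cup\Pi^*$. Let $g$ be the quasiconformal map with coefficient $\nu$ that fixes $0,1,\infty$. Put
\[
\Gamma=g\Gamma_0g^{-1},\qquad\Lambda=g(\hat{\mathbb{R}}).
\]
Then $\Gamma$ is a discrete group of M\"obius maps. It contains with finite index a quasi-Fuchsian closed surface group, whose limit set is the quasicircle $\Lambda$. Let $\Omega_\pm$ be the two components of $\hat{\mathbb{C}}\setminus\Lambda$. We set $\sgn\gamma=-1$ when $\gamma$ exchanges them.

The coefficients $\nu$ and $\nu_f$ have the same supremum norm. They agree on $D(\Pi\cup\Pi^*)$, and this set exhausts $\mathbb{C}\setminus\mathbb{R}$ as $\rho\to0$. Normalized quasiconformal maps converge when their coefficients converge almost everywhere with a common bound less than $1$, see \cite{AB}. Thus for fixed $s$
\begin{equation}\label{conv}
g\to f\quad\text{uniformly on }\hat{\mathbb{C}},\quad\text{as }\rho\to0.
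\end{equation}

Finally, let $O_\pm\subset\HH$ be the union of the open half-spaces over the round discs in $\Omega_\pm$. These sets are connected and disjoint, and each has a convex complement. The set $K$ is the convex hull of $\Lambda$, on which $\Gamma$ acts cocompactly.

It remains to check property 3 of Definition \ref{bc}. Let $Q\subset O_+$ be a half-space. It is minimizing, and $Q\setminus F\Subset U$, so $P(Q;U)\leq P(F\cap Q;U)$. The general inequality
\[
P(F\cup Q;U)+P(F\cap Q;U)\leq P(F;U)+P(Q;U)
\]
then gives $P(F\cup Q;U)\leq P(F;U)$. Since $O_+$ is a countable union of half-spaces, iteration and lower semicontinuity give $P(F\cup O_+;U)\leq P(F;U)$. The same argument for the complement removes $O_-$. $\blacksquare$

\bigskip

\textbf{Construction 2: the random sets.} This construction applies to any boundary condition. Equip $\Xi=[0,1]^\Gamma$ with the product of the Lebesgue measures and the action $(\gamma\omega)_\alpha=\omega_{\gamma^{-1}\alpha}$. A \emph{field} is a Borel map $\omega\mapsto E(\omega)$ into the admissible sets such that
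\[
E(\gamma\omega)=\gamma*E(\omega)\quad\text{almost surely, for every }\gamma.
\]
Fields that agree almost surely are identified.

Choose a continuous compactly supported $\chi\geq0$ with $\sum_\gamma\chi(\gamma x)=1$ for $x\in K$. Define the area density and the distance of fields by
\[
e(E)=\EE\int\chi\,d|DE|,\qquad d(E,F)=\EE\int_{E\sd F}\chi.
\]
The first integral means $\int_0^\infty P(E;\{\chi>t\})\,dt$ and may be infinite. The perimeter measure of an admissible set is carried by $K$. So $e(E)<\infty$ implies $\EE P(E;U)<\infty$ for every bounded $U$.

If $\sum_kd(E_k,E_{k+1})<\infty$, then by equivariance $E_k(\omega)$ converges almost surely in $L^1_{\rm loc}$. Hence the fields form a complete metric space. By Fatou's lemma $e$ is lower semicontinuous on it.

There is a field with $e<\infty$. Take a bounded open set $V$ with smooth boundary and with $\Gamma V\supset K$. For $x\in K$, pick the $\gamma$ with the largest $\omega_\gamma$ among those with $x\in\gamma V$, and put $x$ into $E(\omega)$ if $\sgn\gamma=1$. Then add $O_+$. Near $\supp\chi$ the result is one of finitely many Boolean combinations of $O_\pm$ and translates of $V$, so its perimeter there is bounded.

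Ekeland's variational principle \cite{E} now gives, for every $\varepsilon>0$, a field $E_\varepsilon$ with $e(E_\varepsilon)<\infty$ and
\begin{equation}\label{ek}
e(E_\varepsilon)\leq e(F)+\varepsilon\,d(E_\varepsilon,F)\quad\text{for all fields }F.\qquad\blacksquare
\end{equation}

\bigskip

The next lemma says that the twisting in Construction 1 forces every solution to break the symmetry.

\begin{lemma}\label{nosym}
The parameters $s,\rho$ of Construction 1 can be chosen so that $\M$ contains no symmetric set.
\end{lemma}

\begin{proof}
Suppose not, and take $s_k\to0$. By (\ref{conv}) we can choose $\rho_k$ so small that, for all $|j|\leq1/s_k$, the points $g(\pm\lambda^j)$ are within $1/k$ of $\pm i^j\lambda^j$. Let $E_k$ be a symmetric minimizing set for these parameters.

The half-turn $ga_jg^{-1}$ has sign $-1$, so it exchanges $E_k$ with the interior of its complement. A fixed point of this half-turn can belong to neither. Hence $\partial E_k$ contains its axis, which is the geodesic joining the two points $g(\pm\lambda^j)$.

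By (M1), a subsequence of $E_k$ converges to a minimizing set $E$. Every $t\in[-1,1]$ is a limit of numbers $js_k$ with $j$ even, and also of such numbers with $j$ odd. By (M3), $\partial E$ therefore contains the geodesic joining $\pm e^t$ and the geodesic joining $\pm ie^t$. As $t$ varies, these sweep out pieces of two vertical planes that cross at a right angle. This contradicts (M2).
\end{proof}

\section{Random minimizing sets}

In the first two subsections the manifold, the group and the boundary condition are arbitrary.

\subsection{Stability under bounded surgeries}

\begin{theorem}\label{surgery}
Almost surely $E_\varepsilon(\omega)\in\M_\varepsilon$.
\end{theorem}

\begin{proof}
Write $E=E_\varepsilon$, and suppose the claim fails. Then there are balls $U'\Subset U$ such that, with positive probability, some admissible $F$ satisfies
\begin{equation}\label{gain}
F\sd E(\omega)\subset U',\qquad P(F;U)+\varepsilon|F\sd E(\omega)|<P(E(\omega);U).
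\end{equation}
This is a Borel condition on the pair $(\omega,F)$. By the Jankov--von Neumann selection theorem \cite[18.1]{K}, we can choose such an $F=F(\omega)$ as a Borel function on an event $A$ of positive probability.

The set $T=\{\gamma\neq1:\gamma U\cap U\neq\varnothing\}$ is finite. Almost every $\omega$ has distinct coordinates, and hence has a neighborhood disjoint from its translates by $T$. Intersecting $A$ with a suitable member of a countable base of $\Xi$, we keep its probability positive and obtain
\begin{equation}\label{sparse}
\gamma A\cap A=\varnothing\quad\text{for all }\gamma\in T.
\end{equation}

For every $\gamma$ with $\gamma^{-1}\omega\in A$, replace $E(\omega)$ inside $\gamma U$ by $\gamma*F(\gamma^{-1}\omega)$. By (\ref{sparse}) the balls used are pairwise disjoint, and each replacement changes the set only within $\gamma U'$. The result $\tilde E$ is again a field.

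For $\omega\in A$ consider the signed measure
\[
m_\omega=|DF(\omega)|-|DE(\omega)|+\varepsilon\,\mathbf{1}_{F(\omega)\sd E(\omega)}\,d\mathrm{vol},
\]
which is carried by $K\cap U$. By (\ref{gain}) its total mass is negative. Its total variation is at most $2P(E(\omega);U)$, which is integrable. Using the invariance of the measure on $\Xi$, we get
\begin{align*}
e(\tilde E)+\varepsilon\,d(E,\tilde E)-e(E)
&=\sum_\gamma\EE\Big[\mathbf{1}_A(\gamma^{-1}\omega)\int\chi(\gamma x)\,dm_{\gamma^{-1}\omega}(x)\Big]\\
&=\EE\Big[\mathbf{1}_A(\omega)\int\sum_\gamma\chi(\gamma x)\,dm_\omega(x)\Big]\\
&=\EE\big[\mathbf{1}_A(\omega)\,m_\omega(U)\big]<0.
\end{align*}
This contradicts (\ref{ek}).
\end{proof}

\subsection{Persistence of entropy}\label{entropy}

From now on $\Gamma$ is nonamenable. This means that, for a finite symmetric generating set $S$ containing $1$, there is $h>0$ with
\begin{equation}\label{iso}
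|SA|\geq(1+h)|A|\quad\text{for all finite }A\subset\Gamma.
\end{equation}
For a finite partition $\PP$ of a probability space on which $\Gamma$ acts, let $H(\PP)$ be its Shannon entropy, and let $\PP^r=\bigvee_{\gamma\in S^r}\gamma\PP$.

\begin{lemma}\label{ent}
Every finite measurable partition $\PP$ of $\Xi$ satisfies
\begin{equation}\label{growth}
H(\PP^r)\geq(1+h)^rH(\PP),\qquad r\geq1.
\end{equation}
\end{lemma}

\begin{proof}
By approximation we may assume that $\PP$ depends on finitely many coordinates. Attach to each $\gamma$ an independent uniform time $t_\gamma\in[0,1]$. Let $\mathcal{G}_\gamma$ be the $\sigma$-field generated by all the times and by the coordinates $\omega_\beta$ with $t_\beta<t_\gamma$. For a finite partition $\mathcal{Q}$ depending on finitely many coordinates, the chain rule for mutual information gives
\[
H(\mathcal{Q})=\sum_\gamma I(\mathcal{Q};\omega_\gamma\,|\,\mathcal{G}_\gamma).
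\]
Here the coordinates on which $\mathcal{Q}$ does not depend contribute nothing and can be dropped from the conditioning.

Put $\varphi(\gamma)=I(\PP;\omega_\gamma\,|\,\mathcal{G}_\gamma)$. Then $\sum_\gamma\varphi(\gamma)=H(\PP)$, and by invariance $I(\alpha\PP;\omega_\gamma\,|\,\mathcal{G}_\gamma)=\varphi(\alpha^{-1}\gamma)$. Since $\PP^r$ refines $\alpha\PP$ for each $\alpha\in S^r$,
\[
H(\PP^r)\geq\sum_\gamma\max_{\alpha\in S^r}\varphi(\alpha^{-1}\gamma)
=\int_0^\infty\big|S^r\{\varphi>t\}\big|\,dt.
\]
By (\ref{iso}) this is at least $(1+h)^r\int_0^\infty|\{\varphi>t\}|\,dt=(1+h)^rH(\PP)$.
\end{proof}

\medskip

The constant in (\ref{growth}) does not depend on the partition. So it survives any amount of surgery, and also the limit $\varepsilon\to0$.

\begin{theorem}\label{measure}
There is a $\Gamma$-invariant probability measure $\mu$ on $\M$ for which every finite Borel partition satisfies (\ref{growth}). If $\M$ contains no symmetric set, then every measure with these properties is non-atomic.
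\end{theorem}

\begin{proof}
Let $\mu_k$ be the law of $E_{1/k}$. By Theorem \ref{surgery} it is an invariant measure on the compact space $\M_1$, carried by $\M_{1/k}$. Let $\mu$ be a weak limit point. It is invariant, and it is carried by each of the closed sets $\M_{1/k}$, hence by $\M$.

Pulling partitions back to $\Xi$, we see that (\ref{growth}) holds for each $\mu_k$. If the cells of $\PP$ have $\mu$-null boundaries, then so do the cells of $\PP^r$, and the inequality passes to the limit. Sets with null boundary are dense in the measure algebra of $\mu$. So the inequality holds for all finite Borel partitions.

Suppose that $E$ is an atom. Its orbit is finite, by invariance. Let $\PP$ consist of the points of this orbit and of the complement of the orbit. Then $\PP^r=\PP$, and (\ref{growth}) forces $H(\PP)=0$. Thus $\mu=\delta_E$, and $E$ is symmetric.
\end{proof}

\subsection{The solutions of the asymptotic Plateau problem}

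A surface in $\HH$ \emph{spans} $\Lambda$ if its set of limit points at infinity is exactly $\Lambda$.

\begin{theorem}\label{main}
There is a quasicircle $\Lambda$, the limit set of a quasi-Fuchsian closed surface group, with the following properties.

\textbf{1.} It is spanned by continuum many connected, smooth, properly embedded, absolutely area-minimizing surfaces.

\textbf{2.} There are a discrete set $Z\subset\HH$, a point $p$ and constants $c,C>0$ such that the following holds for all large $R$. The set $Z\cap B(p,R)$ has at most $Ce^{2R}$ points, and these surfaces divide it into two parts in at least $\exp(e^{cR})$ different ways.
\end{theorem}

\begin{proof}
Take $\Gamma$ and $\Lambda$ as in Lemma \ref{nosym}, and $\mu$ as in Theorem \ref{measure}. For $E\in\M$ the surface $\partial E$ may be disconnected, so we first select one of its components equivariantly.

Each component of $\partial E$ is properly embedded and divides $\HH$ into two parts. It avoids the connected sets $O_+$ and $O_-$. Call it \emph{separating} if these sets lie on different sides of it. A compact path from $O_+$ to $O_-$ transverse to $\partial E$ crosses $\partial E$ a finite, odd number of times. It crosses a component an odd number of times exactly when that component is separating. So the number of separating components is finite and odd.

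These components are disjoint, hence linearly ordered from $O_+$ to $O_-$. Let $\Sigma$ be the middle one, and let $\pi(E)$ be the side of $\Sigma$ that contains $O_+$. Elements of sign $1$ preserve the order, and the others reverse it. Therefore
\[
\pi(\gamma*E)=\gamma*\pi(E).
\]

The set $E'=\pi(E)$ is admissible. It is also minimizing. Indeed, if $F\sd E'\Subset U$, compare $E$ with $(E\sd E')\sd F$. The boundary of $E\sd E'$ is $\partial E\setminus\Sigma$, so
\[
P(E;U)\leq P(E;U)-P(E';U)+P(F;U),
\]
that is, $P(E';U)\leq P(F;U)$.

The map $\pi:\M\to\M$ is Borel. To see this, note that $\partial E'$ is connected exactly when, for every $k$, the set $\partial E'\cap\bar B(o,k)$ lies in one component of the compact set $\partial E'\cap\bar B(o,l)$ for some $l$; here $o$ is a fixed point. By (M3) this is a Borel condition. So the relation ``$E'\in\M$, and $\partial E'$ is a connected subset of $\partial E$'' is Borel with finite sections. By the Lusin--Novikov theorem \cite[18.10]{K} its sections can be listed by Borel functions, and we pick the middle member with respect to inclusion.

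The measure $\mu'=\pi_*\mu$ is invariant and inherits (\ref{growth}) from $\mu$. By Lemma \ref{nosym} and Theorem \ref{measure} it is non-atomic. Hence there are continuum many sets in $\M$ with connected boundary.

Each of these boundaries spans $\Lambda$. It lies in the convex hull $K$, so it has no limit points outside $\Lambda$. Conversely, every half-space neighborhood of a point of $\Lambda$ meets both $O_+$ and $O_-$, and so it meets the surface. This proves part 1.

Since $\mu'$ is not a point mass, the function $x\mapsto\mu'\{E:x\in E\}$ lies strictly between $0$ and $1$ on a set of positive volume. By Fubini's theorem we can choose $p$ in this set with $\mu'\{E:p\in\partial E\}=0$. Put $Z=\Gamma p$. By invariance, almost surely no point of $Z$ lies on $\partial E$.

Let $\PP$ be the partition of $\M$ according to whether $p\in E$. Then $H(\PP)>0$. Up to null sets, the cell of $\PP^r$ containing $E$ is determined by $E\cap S^rp$. So by (\ref{growth}) the set $E\cap S^rp$ takes at least
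\[
\exp\big((1+h)^rH(\PP)\big)
\]
values. Finally, $S^rp\subset B(p,C'r)$ for some constant $C'$, and $|Z\cap B(p,R)|\leq Ce^{2R}$ by comparison of volumes. This proves part 2.
\end{proof}

\section{Minimizing hypersurfaces of positive density in covering spaces}

The millefeuilles of \cite{GRS} are themselves minimizing boundaries, of positive density in the Lobachevsky plane. Their construction uses hyperbolic geometry. Theorem \ref{measure} shows that nonamenability alone suffices, in any dimension and for any periodic metric. The result may be compared with the theorem of Brooks \cite{Br}, which characterizes the amenability of a deck group by the bottom of the spectrum of the cover.

\begin{theorem}\label{cover}
Let $X$ be a connected normal cover of a closed Riemannian manifold, with deck group $G$.

\textbf{1.} If $G$ is nonamenable, then $X$ contains continuum many minimizing sets. Moreover, for every $\eta>0$ there is $R$ such that, for every finite set $Z\subset X$, some minimizing boundary passes within distance $R$ of at least $(1-\eta)|Z|$ points of $Z$.

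\textbf{2.} If $G$ is amenable, then for all $\eta,R>0$ there is a nonempty finite set $Z\subset X$ such that every minimizing boundary passes within distance $R$ of at most $\eta|Z|$ points of $Z$.
\end{theorem}

\begin{proof}
\textbf{1.} Take $\Gamma=G\times\{\pm1\}$, with the second factor acting trivially on $X$. Let $\sgn$ be the projection to this factor, and let $O_\pm=\varnothing$. No set equals its complement, so there are no symmetric sets. Theorem \ref{measure} gives a non-atomic invariant measure $\mu$ on the minimizing sets. In particular, there are continuum many of them.

Almost surely $E$ is neither $\varnothing$ nor $X$, so $\partial E\neq\varnothing$. Fix $x_0\in X$, and choose $R_0$ with
\[
\mu\{\operatorname{dist}(x_0,\partial E)\leq R_0\}\geq1-\eta.
\]
By invariance the same bound holds at every point of $X$, with $R_0$ replaced by $R=R_0+\operatorname{diam}(X/G)$. Summing over $Z$, we see that the expected number of its points within distance $R$ of $\partial E$ is at least $(1-\eta)|Z|$.

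\textbf{2.} Choose a smooth compactly supported $\chi\geq0$, positive on the ball $B=B(x_0,R+1)$, with $\sum_{\gamma\in G}\chi(\gamma^{-1}x)=1$ on $X$. Let $T$ be the finite set of those $\gamma$ for which $\gamma\supp\chi$ meets $\supp\chi$. For a finite set $\Phi\subset G$, let $\partial\Phi$ be the set of those $\gamma$ for which $\gamma T$ meets both $\Phi$ and its complement. By amenability, $|\partial\Phi|/|\Phi|$ can be made arbitrarily small.

The function $u(x)=\sum_{\gamma\in\Phi}\chi(\gamma^{-1}x)$ is constant on $\gamma\supp\chi$ for $\gamma\notin\partial\Phi$. It equals $1$ there if also $\gamma\in\Phi$. Thus $\int|\nabla u|\leq C|\partial\Phi|$, with $C$ independent of $\Phi$. By the coarea formula and Sard's theorem, some set $A=\{u>t\}$ with $0<t<1$ has a smooth boundary of area at most $C|\partial\Phi|$. This set is bounded, and it contains $\gamma B$ for all $\gamma\in\Phi\setminus\partial\Phi$.

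Let $E$ be minimizing. Comparison with $E\setminus A$ gives $P(E;A)\leq C|\partial\Phi|$. On the other hand, by (M3), each $\gamma\in\Phi\setminus\partial\Phi$ with $\operatorname{dist}(\gamma x_0,\partial E)\leq R$ satisfies $P(E;\gamma B)\geq c_0$. The balls $\gamma B$ overlap at most $|T|$ times. Hence at most $(1+C|T|/c_0)|\partial\Phi|$ points of $Z=\Phi x_0$ lie within distance $R$ of $\partial E$. For a suitable $\Phi$ this is less than $\eta|Z|$.
\end{proof}

\medskip

The density in part 1 is weaker than that of \cite{GRS}, where the interfaces meet every ball of some fixed radius. We do not know whether this stronger property can be achieved for all nonamenable covers.

\begin{thebibliography}{HW2}

\bibitem[AB]{AB} L. Ahlfors, L. Bers, Riemann's mapping theorem for variable metrics, Ann. of Math. 72 (1960).

\bibitem[A1]{A1} M. Anderson, Complete minimal varieties in hyperbolic space, Invent. Math. 69 (1982).

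\bibitem[A2]{A2} M. Anderson, Complete minimal hypersurfaces in hyperbolic $n$-manifolds, Comment. Math. Helv. 58 (1983).

\bibitem[B]{B} L. Bowen, On the existence of completely saturated packings and completely reduced coverings, Geom. Dedicata 98 (2003).

\bibitem[Br]{Br} R. Brooks, The fundamental group and the spectrum of the Laplacian, Comment. Math. Helv. 56 (1981).

\bibitem[C]{C} B. Coskunuzer, On the number of solutions to the asymptotic Plateau problem, J. G\"okova Geom. Topol. 5 (2011).

\bibitem[CHV]{CHV} E. Cs\'oka, V. Harangi, B. Vir\'ag, Entropy and expansion, Ann. Inst. H. Poincar\'e Probab. Statist. 56 (2020).

\bibitem[DCL]{DCL} M. D'Achille, L. Coquille, A. Le Ny, Extremal Ising Gibbs states on Lobachevsky lattices, arXiv:2504.19553.

\bibitem[E]{E} I. Ekeland, On the variational principle, J. Math. Anal. Appl. 47 (1974).

\bibitem[GRS]{GRS} D. Gandolfo, J. Ruiz, S. Shlosman, A manifold of pure Gibbs states of the Ising model on the Lobachevsky plane, arXiv:1310.5898.

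\bibitem[HL]{HL} R. Hardt, F.-H. Lin, Regularity at infinity for area-minimizing hypersurfaces in hyperbolic space, Invent. Math. 88 (1987).

\bibitem[HLS]{HLS} Z. Huang, B. Lowe, A. Seppi, Uniqueness and non-uniqueness for the asymptotic Plateau problem in hyperbolic space, preprint (2023).

\bibitem[HW1]{HW1} Z. Huang, B. Wang, Counting minimal surfaces in quasi-Fuchsian three-manifolds, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[HW2]{HW2} Z. Huang, B. Wang, Complex length of short curves and minimal fibrations of hyperbolic three-manifolds fibering over the circle, Proc. London Math. Soc. 118 (2019).

\bibitem[K]{K} A. Kechris, Classical Descriptive Set Theory, Springer, 1995.

\bibitem[M]{M} F. Maggi, Sets of Finite Perimeter and Geometric Variational Problems, Cambridge University Press, 2012.

\bibitem[SS]{SS} C. Series, Ya. Sinai, Ising models on the Lobachevsky plane, Comm. Math. Phys. 128 (1990).

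\bibitem[S]{S} L. Simon, Lectures on Geometric Measure Theory, Australian National University, 1983.

\bibitem[V]{V} J. Vereecke, Uncountably many extremal Series--Sinai states for the Ising model on Lobachevsky lattices, arXiv:2607.08632.

\end{thebibliography}

\end{document}
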